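\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hck}{\mathrm{Hck}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Heis}{\mathrm{Heis}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\ca}{\mathcal}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\wt}{\widetilde}
\newcommand{\tT}{\widetilde{\Theta}}

\begin{document}

\title{Geometric theta lifting\\ on the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

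\begin{abstract}
For an even orthogonal group $G$ and a symplectic group $H$ over a non-archimedean local field of odd residue characteristic, we extend the Weil representation to a sheaf on $\Bun_G\times\Bun_H$. We prove that the Hecke operators attached to the standard representations of the two dual groups agree on this sheaf, equivariantly for the Weil group, up to a quadratic twist and the summands predicted by Arthur's $\mathrm{SL}_2$. As applications, we obtain a theta lifting functor intertwining these operators, and a local proof that Fargues--Scholze parameters are functorial for the theta correspondence, also modulo $\ell$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field of odd residue characteristic $p$. Fix a prime $\ell\nmid 2p$, let $R$ be the ring of Witt vectors of $\overline{\mathbb F}_\ell$, and let $\Lambda=R/\ell^s$ for some $s\geq1$. Let $V$ be a quadratic space over $F$ of dimension $2m\geq2$ with discriminant character $\chi$, and let $W$ be a symplectic space of dimension $2n\geq2$. Put $G=\SO(V)$ and $H=\Sp(W)$. A non-trivial smooth character $\psi\colon F\to R^\times$ determines the Weil representation $\omega_{V,W}$ of $G(F)\times H(F)$. Since the work of Rallis \cite{Ral}, the theta correspondence defined by $\omega_{V,W}$ has been understood as an instance of Langlands functoriality.

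Fargues and Scholze \cite{FS} construct $L$-parameters from Hecke operators on the stack of bundles on the Fargues--Fontaine curve. The representation $\omega_{V,W}$ is a sheaf on a single open stratum of
\[ \Bun:=\Bun_G\times\Bun_H, \]
and Hecke operators do not preserve strata. The problem of geometrizing the local theta correspondence is to extend $\omega_{V,W}$ to a sheaf on all of $\Bun$ on which the Hecke operators of the two groups agree. For a projective algebraic curve, such a kernel was constructed by Lysenko \cite{Ly1,Ly2}. To our knowledge, none has been constructed on the Fargues--Fontaine curve.

Let $\St$ denote the standard representation of ${}^LG$ or of ${}^LH$, of rank $2m$ or $2n+1$, and let
\[ T_G,\,T_H\colon D(\Bun)\to D(\Bun\times\Div^1) \]
be the corresponding Hecke operators. We regard characters of the Weil group $W_F$ as local systems on $\Div^1$, and we abbreviate $[2j](j)$ to $\{j\}$. Our main result is the following.

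\begin{thm}[Theorems \ref{thm:construction} and \ref{thm:hecke}]\label{thm:intmain}
There is an object $\Theta\in D(\Bun)$ with the following properties.
\begin{enumerate}
\item For every quadratic space $V'$ with the dimension and discriminant of $V$, the restriction of $\Theta$ to the open stratum attached to $(V',W)$ is $\omega_{V',W}\otimes_R\Lambda$.
\item In $D(\Bun\times\Div^1)$ there are isomorphisms
\begin{align*}
\chi\otimes T_H\Theta&\cong T_G\Theta\oplus\bigoplus_{|j|\leq n-m}\Theta\{j\} &&\text{if } m\leq n,\\
T_G\Theta&\cong(\chi\otimes T_H\Theta)\oplus\bigoplus_{|j|< m-n}\Theta\{j\} &&\text{if } m>n.
\end{align*}
\end{enumerate}
\end{thm}

The kernel $\Theta$ defines a functor $\theta\colon D(\Bun_G)\to D(\Bun_H)$ which extends the derived theta lift of smooth representations. The operator $T_G$ encodes the cohomology of orthogonal local Shimura varieties, and $T_H$ that of quasi-minuscule symplectic shtuka spaces. Theta lifting intertwines them, together with their Weil group actions. In equal rank the statement reads as follows.

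\begin{cor}[Corollary \ref{cor:functor}]
If $m=n$, then functorially in $A\in D(\Bun_G)$ we have
\[ \chi\otimes T_H\theta(A)\cong\theta(T_GA)\oplus\theta(A) \]
in $D(\Bun_H\times\Div^1)$.
\end{cor}

The isomorphisms we construct are rigid enough to compare excursion operators. Write $\varphi_\pi$ for the Fargues--Scholze parameter of $\pi$.

\begin{thm}[\S\ref{ssec:param}]\label{thm:intparam}
Let $E$ be an algebraically closed field over $R$, of characteristic $0$ or $\ell$. Let $\pi$ and $\sigma$ be irreducible smooth $E$-representations of $G(F)$ and $H(F)$ such that $\pi\otimes\sigma$ is a subquotient of $\omega_{V,W}\otimes_RE$. Then, up to semisimplification,
\begin{align*}
\chi\otimes(\St\circ\varphi_\sigma)&\cong(\St\circ\varphi_\pi)\oplus\bigoplus_{|j|\leq n-m}|\cdot|^j&&\text{if } m\leq n,\\
\St\circ\varphi_\pi&\cong\bigl(\chi\otimes(\St\circ\varphi_\sigma)\bigr)\oplus\bigoplus_{|j|<m-n}|\cdot|^j&&\text{if } m>n.
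\end{align*}
\end{thm}

\begin{rem}
For $p$-adic $F$, Fargues--Scholze parameters have been compared with endoscopic ones by global methods, for classical groups of types $A$, $B$, $D$ and for $\mathrm{GSp}_4$ \cite{Peng,DvHKZ}. Those results do not include $\Sp_{2n}$ for $n\geq3$, and we do not use them. Period sheaves on the Fargues--Fontaine curve have been studied for cotangent bundles \cite{TL}, whereas $V\otimes W$ has in general no invariant polarization. For type II dual pairs, the action of integral Bernstein centers on the Weil representation is studied in \cite{MT}.
\end{rem}

\begin{rem}
Lysenko works with split groups and $\overline{\mathbb Q}_\ell$-coefficients, and treats all representations of the dual groups. We allow any $V$ and torsion coefficients, but we prove the Hecke property only for the standard representations. We do not treat $p=2$ or $\ell=2$.
\end{rem}

Lysenko's construction uses the determinant of cohomology. This is not available to us, because the cohomology groups of a bundle are Banach--Colmez spaces. We replace it by a Stone--von Neumann theorem for torsors under Heisenberg groups on the curve. It follows the model of the geometric Weil representation \cite{GH,LL}, and its proof uses the Fourier analysis of Ansch\"utz and Le Bras \cite{ALB}. This determines $\Theta$ up to a $\mu_4$-gerbe. The classical Weil representation splits the gerbe on the semistable locus, and the splitting extends because the complement has codimension at least two. That step is the analogue for gerbes of an argument for local systems due to Hamann--Imai and Wild \cite[\S3.4]{HI}.

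As in \cite{Ly2}, we prove the Hecke property after passing to infinite level at the leg. There both Hecke translates of $\Theta$ are integrals over one cone, consisting of the tensors $v\otimes w$ with $v$ isotropic, and they can differ only at its vertex. A bound on cohomological degrees controls the difference. The bound is the monopole formula familiar from Coulomb branches \cite{BDFRT}.

In \S\ref{sec:heis} we prove the Stone--von Neumann theorem and study its behavior under modifications. In \S\ref{sec:theta} we construct $\Theta$ and prove Theorem \ref{thm:intmain}. The applications are in \S\ref{sec:app}.

\subsection*{Notation}
\begin{itemize}
\item All $v$-stacks are small and live over an algebraic closure of the residue field of $F$. We write $D(Y)=D_{\text{\'et}}(Y,\Lambda)$. All functors are derived. We use $f_!$ from \cite{Sch} for representable maps and from \cite{GHW} for the stacky maps in \S\ref{sec:heis} and \S\ref{ssec:functor}.
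\item We write $\int_Y$ for $!$-pushforward along a projection with fiber $Y$, and $A(\phi)$ for the pullback of a sheaf $A$ along a map $\phi$. Manipulations of such integrals are applications of base change and the projection formula. Pullbacks from the base are usually suppressed.
\item An invertible object of $D(Y)$ is locally a shift of $\Lambda$; see \cite[\S IV.2]{FS}. A map $f$ is \emph{acyclic} if $f^*$ is fully faithful after every base change. This condition is $v$-local on the target.
\item $X_S$ is the relative Fargues--Fontaine curve. For $x\in\Div^1(S)$, we write $B^+$ for the completion of $\ca O_{X_S}$ along $x$, $t$ for a local equation of $x$, and $B=B^+[1/t]$. For a vector bundle $M$, we write $M^+$ for its completion along $x$, and $\overline M=M^+/tM^+$.
\item On stacks over $\Div^1$, the sheaf $\Lambda(1)$ is given by the cyclotomic character of $W_F$. Thus $\int_Y\Lambda=\Lambda\{-r\}$ for an affine space $Y$ of dimension $r$ over $B^+/t$.
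\item A torsion $B^+$-module has \emph{constant type} if it is locally a finite direct sum of modules $B^+/t^i$. Its length is the sum of the exponents.
\item We fix an embedding $R\subset\mathbb C$ and a decomposition $W=L_0\oplus K_0$ into Lagrangians. The usual formulas of the Schr\"odinger model \cite{Kud,MVW} involve only roots of unity of order prime to $\ell$ and powers of $\sqrt p$. They define $\omega_{V,W}$ on $C_c^\infty(V\otimes K_0,R)$, with $\mathrm O(V)$ acting linearly.
\end{itemize}

\section{Schr\"odinger sheaves}\label{sec:heis}

Let $S$ be a $v$-stack. The assertions of this section are $v$-local or are proved by constructions that commute with base change, so the reader may take $S$ affinoid perfectoid.

\subsection{Orthogonality}

For a vector bundle $\ca E$ on $X_S$, let $\ca H^i(\ca E)$ be its cohomology $v$-sheaves and $\ca P(\ca E)$ the Picard stack of $\ca E$-torsors. The map $\ca H^0(\ca E)\to S$ is partially proper and representable in locally spatial diamonds. If $\ca E$ has negative slopes, the same holds for $\ca P(\ca E)=\ca H^1(\ca E)$. If $\ca E$ has positive slopes, then $\ca P(\ca E)=[S/\ca H^0(\ca E)]$, and $\ca H^0(\ca E)$ is cohomologically smooth and acyclic over $S$, with $\int_{\ca H^0(\ca E)}\Lambda$ invertible. For these facts see \cite[II.2.16, II.3.5, V.2.1]{FS} and \cite[Lemma 2.1]{HI}.

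Locally, any $\ca E$ is the kernel of a surjection $\ca E_0\to\ca E_1$ of bundles with positive slopes, so that $\ca P(\ca E)=[\ca H^0(\ca E_1)/\ca H^0(\ca E_0)]$. Hence $\ca P(\ca E)$ is always acyclic over $S$, and $\int_{\ca P(\ca E)}\Lambda$ is invertible.

The character $\psi$ defines a rank one local system $\ca L$ on $\ca P(\ca O)=[S/\underline F]$. We also write $\ca L$ for its pullback along the boundary map $B/B^+\to\ca P(\ca O)$. The following lemma is the basic computation behind the Fourier transform of \cite{ALB}.

\begin{lem}\label{lem:orth}
Let $(\Gamma,\Gamma')$ be one of the following pairs, with its natural pairing to $\ca P(\ca O)$:
\begin{enumerate}
\item $(\ca H^0(\ca E),\ca H^1(\ca E^\vee))$, where $\ca E$ has positive slopes;
\item $(\ca P(\ca E),\ca H^0(\ca E^\vee))$, where $\ca E$ is any vector bundle;
\item two torsion $B^+$-modules of constant type, with a perfect pairing to $B/B^+$.
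\end{enumerate}
Then $\int_{\gamma\in\Gamma}\ca L(\langle\gamma,\gamma'\rangle)\in D(\Gamma')$ is supported on the zero section, where it equals $\int_\Gamma\Lambda$.
\end{lem}

\begin{proof}
The zero section is closed. So we may assume that $S$ is a geometric point and $\gamma'\neq0$, and we must show that $K=\int_\Gamma\ca L(\langle-,\gamma'\rangle)$ vanishes. Let $\wt\Gamma\to\Gamma$ be the $\underline F$-torsor classified by $\langle-,\gamma'\rangle$. We claim that $\wt\Gamma$ is acyclic.

In cases (1) and (3), $\gamma'$ is a non-split extension $0\to\ca O\to\ca E'\to\ca E\to0$, where $\ca E$ is positive or torsion, and $\wt\Gamma=\ca H^0(\ca E')$. The slopes of $\ca E'$ are non-negative, and $\Hom(\ca E',\ca O)=0$. So $\ca E'$ is the sum of a positive bundle and a torsion sheaf, which proves the claim. In case (2), $\gamma'$ is a non-zero map $\ca E\to\ca O$. Then $\wt\Gamma$ is an extension of $\ca H^0(\operatorname{coker}\gamma')$ by $\ca P(\ker\gamma')$, and both are acyclic.

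Translation on $\Gamma$ gives an isomorphism $K\otimes\ca L(\langle-,\gamma'\rangle)\cong K$ on $\Gamma$. On $\wt\Gamma$ this becomes an automorphism of $K$ which transforms under $F$ by $\psi^{\pm1}$. By acyclicity it comes from $S$, so it is also $F$-invariant. Since $\psi(c)-1$ is a unit for some $c\in F$, we get $K=0$.
\end{proof}

\subsection{The Stone--von Neumann theorem}

For a vector bundle $N$ on $X_S$ with an alternating form, let $\Heis(N)=N\times\mathbb G_a$ with multiplication
\[ (u,c)(u',c')=(u+u',\,c+c'+\tfrac12\langle u,u'\rangle), \]
and let $\hh(N)\to S$ be the stack of $\Heis(N)$-torsors. It is an $\underline F$-gerbe over $\ca P(N)$. Let $D_\psi(\hh(N))$ be the full subcategory of objects on whose cohomology sheaves $F$ acts through $\psi$.

As $F$ is a union of pro-$p$ groups, taking $F$-coinvariants is exact. Hence an object on an $\underline F$-gerbe descends uniquely if $F$ acts trivially on its cohomology sheaves. In particular, for the action of $\ca P(\ca O)$ on $\hh(N)$ we have
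\begin{equation}\label{eq:central}
A(y\cdot c)\cong A(y)\otimes\ca L(c)\qquad\text{for } A\in D_\psi(\hh(N)).
\end{equation}

\begin{defn}
Let $M$ be a symplectic bundle on $X_S$. A \emph{Schr\"odinger sheaf} for $M$ is an object $\ca S\in D_\psi(\hh(M))$ such that $K\mapsto K\otimes\ca S$ is an equivalence $D(S)\to D_\psi(\hh(M))$, and remains so after every base change.
\end{defn}

This condition is $v$-local on $S$. Let $L\subset M$ be a Lagrangian subbundle. Then $\hh(L)=\ca P(L)\times\ca P(\ca O)$, and $i_L\colon\hh(L)\to\hh(M)$ is the base change of the zero section $S\to\ca P(M/L)=\ca P(L^\vee)$. We put
\[ \ca S_L=i_{L!}\ca L. \]
If $M$ and $L$ are constant, this is the compact induction of $\psi$ that defines the classical Schr\"odinger representation.

\begin{prop}\label{prop:svn}
Every symplectic bundle has a Lagrangian subbundle $v$-locally on $S$. For every Lagrangian subbundle $L$, the object $\ca S_L$ is a Schr\"odinger sheaf.
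\end{prop}

\begin{proof}
Locally on $S$, choose $k>0$ such that $M(k)$ has positive slopes. The nowhere vanishing sections form an open subspace of $\ca H^0(M(k))$ by \cite[IV.1.20]{FS}. Its geometric fibers are non-empty. Indeed, two positive line bundles have sections without common zeros. A positive stable bundle of higher rank is the pushforward of a line bundle from an unramified cover, and a section vanishing at only one point of the cover will do. So this open subspace is a $v$-cover of $S$. On it we have a subbundle $l\cong\ca O(-k)$ of $M$. Continuing with $l^\perp/l$, we find a Lagrangian subbundle with negative slopes.

For any Lagrangian $L$, put $\Gamma=\ca H^0(L^\vee)$. Then $\hh(L)\times_{\hh(M)}\hh(L)=\Gamma\times\hh(L)$. A section $\gamma$ acts on $\hh(L)$ by contracted product with its preimage in $\Heis(M)$, which is a bitorsor under $L\times\mathbb G_a$. Conjugation by a lift of $\gamma$ is $(l,c)\mapsto(l,c+\langle\gamma,l\rangle)$. So the action has the form
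\[ (y,c)\mapsto(y+\partial\gamma,\ c+\langle\gamma,y\rangle+q(\gamma)) \]
for a map $(\partial,q)\colon\Gamma\to\ca P(L)\times\ca P(\ca O)$ vanishing at $0$. Identifying $D_\psi(\hh(L))$ with $D(\ca P(L))$, we obtain
\[ (i_L^*\ca S_L)(y)=\int_{\gamma\in\Gamma}\ca L(\langle\gamma,y\rangle+q(\gamma)). \]
By Lemma \ref{lem:orth}(2), this gives
\begin{equation}\label{eq:self}
\int_{\ca P(L)}i_L^*\ca S_L\cong\int_{\ca P(L)}\Lambda,
\end{equation}
which is invertible.

Suppose that $L$ has negative slopes. Then $i_L$ is a $\Gamma$-torsor, so $i_L^*$ is fully faithful. For $A\in D_\psi(\hh(M))$, put $A_L=i_L^*A$ and $J(A)=\int_{\ca P(L)}A_L$. The $\Gamma$-equivariance of $A_L$ says that
\[ A_L(y'+\partial\gamma)\otimes\ca L(q(\gamma))\cong A_L(y')\otimes\ca L(-\langle\gamma,y'\rangle). \]
Integrate over $y'$, tensor with $\ca L(\langle\gamma,y\rangle)$, and integrate over $\gamma$. By Lemma \ref{lem:orth}(1), the result is
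\[ J(A)\otimes i_L^*\ca S_L\cong A_L\otimes\textstyle\int_\Gamma\Lambda, \]
functorially in $A$. Together with \eqref{eq:self}, this shows that both composites of $J$ and $-\otimes\ca S_L$ are twists by invertible objects. Hence $\ca S_L$ is a Schr\"odinger sheaf.

Now let $L'$ be any Lagrangian, and locally choose $L$ with negative slopes. Write a bar for the objects attached to $\psi^{-1}$. Then $\ca S_{L'}\cong K\otimes\ca S_L$ and $\overline{\ca S}_{L'}\cong\overline K\otimes\overline{\ca S}_L$ for some $K,\overline K\in D(S)$. The object $\ca S_{L'}\otimes\overline{\ca S}_{L'}$ descends to $\ca P(M)$. By the projection formula, its integral over $\ca P(M)$ is the invertible object \eqref{eq:self} for $L'$. This integral is also $K\otimes\overline K$ tensored with the corresponding integral for $L$. So $K$ is invertible.
\end{proof}

We record three consequences.

\begin{cor}\label{cor:svn}
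\begin{enumerate}
\item Two Schr\"odinger sheaves for $M$ differ by an invertible object of $D(S)$, which is unique up to isomorphism.
\item If $i\colon S'\to S$ is a locally closed immersion, then $i_*K\otimes\ca S\cong i_*(K\otimes i^*\ca S)$.
\item The exterior product of Schr\"odinger sheaves for $M_1$ and $M_2$ descends to a Schr\"odinger sheaf $\ca S_1\boxtimes\ca S_2$ for $M_1\oplus M_2$, and $\ca S_{L_1}\boxtimes\ca S_{L_2}=\ca S_{L_1\oplus L_2}$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from the definition. For (2), an element $c\in F$ acts on $K\otimes i^*\ca S$ as the scalar $\psi(c)$, hence also on its pushforward. So $i_*$ preserves $D_\psi$. The equivalence defined by $\ca S$ commutes with $i^*$, and therefore with its right adjoint. For (3), the map $\hh(M_1)\times_S\hh(M_2)\to\hh(M_1\oplus M_2)$ is a gerbe under the antidiagonal copy of $\underline F$, which acts trivially. The formula for Lagrangians is the K\"unneth formula, and it implies the first assertion locally.
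\end{proof}

\subsection{Modifications}

Fix $x\in\Div^1(S)$. Let $Z(M)$ be the $v$-stack of $\Heis(M)$-torsors on the schematic complement of $x$, together with a trivialization over $\Spec B$ taken modulo the central subgroup $B^+$. It depends only on the restriction of $M$ to the complement of $x$. The group
\[ \widehat{\Heis}=\Heis(M)(B)/B^+=M^+[1/t]\times B/B^+ \]
acts on it from the right.

Let $N$ be a modification of $M$ at $x$ on which the form is regular. Then $u\mapsto(u,0)$ embeds $N^+$ as a subgroup of $\widehat{\Heis}$, and Beauville--Laszlo gluing gives
\[ \hh(N)=Z(M)/N^+. \]
The map $Z(M)\to\hh(N)$ is acyclic, by the proof of \cite[VI.4.1]{FS}. The center $B/B^+$ acts on $\hh(N)$ through $\ca P(\ca O)$, so \eqref{eq:central} applies to it.

Let $M'$ be a symplectic modification of $M$ at $x$, and put $N=M\cap M'$. Assume that $M/N$ has constant type and even length $r$. The form gives a perfect pairing $M/N\times M'/N\to B/B^+$. The maps $g\colon\hh(N)\to\hh(M)$ and $g'\colon\hh(N)\to\hh(M')$ are torsors under $M/N$ and $M'/N$. We define
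\[ \Phi=g'_!g^*\{r/2\}\colon D_\psi(\hh(M))\to D_\psi(\hh(M')). \]
After pullback to $Z(M)$, this reads
\begin{equation}\label{eq:Phi}
(\Phi A)(z)=\int_{u\in M'/N}A(zu)\,\{r/2\}.
\end{equation}

\begin{prop}\label{prop:transport}
\begin{enumerate}
\item The functor $\Phi$ preserves Schr\"odinger sheaves and commutes with $\boxtimes$.
\item Suppose that $M=L\oplus K$ and $M'=L'\oplus K'$ are decompositions into Lagrangians which agree away from $x$, and that $L'/(L\cap L')$ has constant type and length $r/2$. Then $\Phi(\ca S_L)\cong\ca S_{L'}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Phi'$ be the functor in the opposite direction. For $u\in M^+$ and $u'\in M'^+$ we have $uu'=u'u\cdot(0,\langle u,u'\rangle)$. By \eqref{eq:central} and Lemma \ref{lem:orth}(3),
\[ (\Phi'\Phi A)(z)=\int_{u'\in M'/N}\int_{u\in M/N}A(zu')\otimes\ca L(\langle u,u'\rangle)\{r\}\cong A(z). \]
The same holds for $\Phi\Phi'$. So $\Phi$ is a $D(S)$-linear equivalence which commutes with base change, and it preserves Schr\"odinger sheaves. It commutes with $\boxtimes$ by the K\"unneth formula.

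For (2), form $Z(L)$ using the zero form on $L$. It maps to $\ca P(\ca O)$, invariantly under $L^+[1/t]$. The pullback of $\ca S_L$ to $Z(M)$ is the $!$-pushforward of $\ca L$ along
\[ Z(L)\times K^+\to Z(M),\qquad (z,k)\mapsto zk. \]
In \eqref{eq:Phi}, we first integrate over $l\in L'/(L\cap L')$. Since $zkl=zlk\cdot(0,\langle k,l\rangle)$, translation by $l$ twists the sheaf on $Z(L)\times K^+$ by $\ca L(\pm\langle k,l\rangle)$. By Lemma \ref{lem:orth}(3), the integral over $l$ replaces $K^+$ by $K^+\cap K'^+$ and contributes $\{-r/2\}$. The remaining integral over $K'/(K\cap K')$ replaces $K^+\cap K'^+$ by $K'^+$. The result is the pullback of $\ca S_{L'}$.
\end{proof}

\section{The theta sheaf and its Hecke property}\label{sec:theta}

\subsection{Extension from the semistable locus}

Let $\ca V$ and $\ca W$ be the universal quadratic and symplectic bundles over $\Bun$, and put $\ca M=\ca V\otimes\ca W$. Let $\Bun^\circ$ be the open locus where $\ca V$ and $\ca W$ are semistable of slope zero. It is a disjoint union of classifying stacks of groups $\SO(V')(F)\times H(F)$, with $V'$ as in Theorem \ref{thm:intmain}. For $m\geq2$ it is the whole semistable locus. Over the component of $V'$, the stack $\hh(\ca M)$ is the classifying stack of
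\[ (\SO(V')(F)\times H(F))\ltimes\Heis(V'\otimes W)(F). \]
The Weil representations therefore define an object $\omega$ on $\hh(\ca M)|_{\Bun^\circ}$. It is a Schr\"odinger sheaf, because it is locally $\ca S_{V'\otimes L_0}$.

\begin{lem}\label{lem:purity}
\begin{enumerate}
\item Let $J$ be a connected reductive group and $Y\to\Bun_J$ a cohomologically smooth map. An invertible object of $D(Y)$ which is trivial over the semistable locus is trivial.
\item If $m\geq3$, every section over $\Bun^\circ$ of a $\mu_4$-gerbe on $\Bun$ extends to $\Bun$.
\end{enumerate}
\end{lem}

\begin{proof}
We argue as in \cite[\S3.4]{HI}. For torsion coefficients prime to $p$, the stack $\Bun_J$ is cohomologically smooth of dimension $0$, and its stratum attached to $b$ is cohomologically smooth of dimension $-d_b$, where $d_b=\langle2\rho_J,\nu_b\rangle$ \cite[\S IV.1]{FS}. So the $!$-restriction of a local system to this stratum lies in degree $2d_b$. The same holds after smooth pullback. As $d_b\geq1$ for non-basic $b$, sections of local systems extend uniquely from the semistable locus. This proves (1).

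For (2), suppose that the largest slope of $\ca V$ is positive and has multiplicity $k\leq m$. This slope is at least $1/k$, so
\[ d_b\geq\frac1k\sum_{i=1}^k(2m-2i)=2m-k-1\geq2. \]
If $\ca W$ is not semistable, the same computation gives $d_b\geq2n-k+1\geq2$. Since $p$ is odd, we may use the coefficients $\mu_4\cong\mathbb Z/4$. The cohomology supported on the complement of $\Bun^\circ$ then vanishes in degrees at most $3$. So $H^i(\Bun,\mu_4)=H^i(\Bun^\circ,\mu_4)$ for $i\leq2$, which gives (2).
\end{proof}

As $p$ is odd, the sum of four squares is a hyperbolic form. Fix a decomposition $F^4=U\oplus U'$ into isotropic planes. For any symplectic bundle $M$, this gives a canonical decomposition of $M^{\oplus4}$ into Lagrangians $M\otimes U$ and $M\otimes U'$.

\begin{thm}\label{thm:construction}
There is a Schr\"odinger sheaf $\ca S$ for $\ca M$ over $\Bun$ such that
\begin{enumerate}
\item $\ca S\cong\omega$ over $\Bun^\circ$;
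\item $\ca S^{\boxtimes4}\cong\ca S_{\ca M\otimes U}$;
\item the pullback of $\ca S$ to $\Bun_G\times\{W\otimes\ca O\}$ is isomorphic to $\ca S_{\ca V\otimes L_0}$.
\end{enumerate}
\end{thm}

\begin{proof}
We first check (2) for $\omega$. On the component of $V'$, the two sides differ by a character of $\SO(V')(F)\times H(F)$. It is trivial on $H(F)$, which is perfect. The two sides are Schr\"odinger models for the Lagrangians $V'\otimes L_0^{\oplus4}$ and $V'\otimes W\otimes U$, each with the natural action of $\SO(V')(F)$. The standard intertwining operator between them is an integral over a space of the form $V'\otimes F^k$. Since $\SO(V')(F)$ preserves Haar measure on this space, the character is trivial.

Assume that $m\geq3$. Consider the stack on $\Bun$ of pairs consisting of a Schr\"odinger sheaf $\ca S$ and an isomorphism as in (2). For a locally defined $\ca S$, the two sides of (2) differ by an invertible object. Its cohomological degree modulo $4$ does not depend on $\ca S$, so it defines a locally constant function on $\Bun$. This function vanishes on $\Bun^\circ$, hence everywhere. So pairs exist locally.

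The fourth power map on $\Lambda^\times$ is surjective with kernel $\mu_4$. By Corollary \ref{cor:svn}(1), our stack is therefore a $\mu_4$-gerbe. It has the section $\omega$ over $\Bun^\circ$, which extends by Lemma \ref{lem:purity}(2). This gives (1) and (2). Property (3) holds over the semistable locus of $\Bun_G$, hence everywhere by Lemma \ref{lem:purity}(1).

If $m\leq2$, apply this to $V\oplus F^4$ and pull back along $\ca V\mapsto\ca V\oplus\ca O^4$. By Corollary \ref{cor:svn} and descent, the result is $\ca S\boxtimes\ca S_{U\otimes\ca W}$ for a unique Schr\"odinger sheaf $\ca S$. The factor $\ca S_{U\otimes\ca W}$ on $\Bun_H$ satisfies the analogues of (1)--(3), because $H(F)$ is perfect and by Lemma \ref{lem:purity}(1). Cancelling it proves (1)--(3) for $\ca S$.
\end{proof}

\begin{defn}
The \emph{theta sheaf} $\Theta\in D(\Bun)$ is the pullback of $\ca S$ along the section $\Bun\to\hh(\ca M)$ given by the trivial torsor.
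\end{defn}

\begin{rem}
Property (2) gives $\Theta^{\otimes4}\cong\int_{\ca H^0(\ca M^{\oplus2})}\Lambda$. In particular, $\Theta$ is non-zero on every Harder--Narasimhan stratum.
\end{rem}

\subsection{Hecke operators at infinite level}

Put $\ca B=\Bun\times\Div^1$ and $Z=Z(\ca M)\to\ca B$. Let $\tT\in D(Z)$ be the pullback of $\ca S$. The functor
\begin{equation}\label{eq:ff}
D(\ca B)\to D(Z),\qquad K\mapsto K\otimes\tT
\end{equation}
is fully faithful. The trivial torsor with its trivialization gives a section $e\colon\ca B\to Z$ with $e^*\tT=\Theta$.

Let $h_1,h_2\colon\Hck\to\ca B$ be the Hecke groupoid of $G\times H$. For a representation $\rho$ of ${}^L(G\times H)$ on a finite free $\Lambda$-module, let $\IC_\rho$ be its Satake sheaf \cite[Chapter VI]{FS}. The stack $Z$ and the section $e$ depend only on the bundles away from the leg, so they are equivariant for this groupoid. Hence
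\[ T_\rho A=h_{1*}(h_2^*A\otimes\IC_\rho) \]
defines a monoidal action of such representations on $D(Z)$. By proper base change, $e^*$ intertwines it with the usual action on $D(\ca B)$.

Let $\mu$ be a dominant coweight of $G$ or of $H$. Let $i_\mu\colon\Hck_\mu\to\Hck$ be the stratum attached to its Galois orbit, and $d_\mu$ its relative dimension. On this stratum, $h_2^*\ca M$ is a modification of $h_1^*\ca M$ of constant type. Its length is
\[ r_\mu=2n\sum_i|\mu_i|\quad\text{for } G,\qquad r_\mu=2m\sum_i|\mu_i|\quad\text{for } H. \]
By Proposition \ref{prop:transport}(1), there is an invertible object $\lambda_\mu$ on $\Hck_\mu$ such that
\begin{equation}\label{eq:lambda}
h_2^*\ca S\cong\lambda_\mu\otimes\Phi(h_1^*\ca S).
\end{equation}
Take fourth powers in \eqref{eq:lambda}. Theorem \ref{thm:construction}(2) and Proposition \ref{prop:transport}(2) show that $\lambda_\mu^{\otimes4}\cong\Lambda$. So $\lambda_\mu$ is the local system attached to a $\mu_4$-torsor.

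For $A\in D(Z)$, let $\ca R(A)\in D(\ca B)$ be the value at $A$ of the right adjoint of \eqref{eq:ff}. Thus $\Hom(K\otimes\tT,A)=\Hom(K,\ca R(A))$, and $\ca R(K\otimes\tT)=K$.

\begin{prop}\label{prop:bound}
Let $\rho$ be a representation of ${}^LG$ or of ${}^LH$. Then $\ca R(T_\rho\tT)$ has a finite filtration with graded pieces
\[ h_{1*}(\lambda_\mu\otimes i_\mu^!\IC_\rho)\{-r_\mu/2\}. \]
The piece indexed by $\mu$ lies in degrees at least $r_\mu-d_\mu$.
\end{prop}

\begin{proof}
By adjunction, we must compute maps from $K\otimes h_1^*\tT$ to $h_2^*\tT\otimes\IC_\rho$. Over the support of $\IC_\rho$, both objects are pulled back from $\hh(h_2^*\ca M(-kx))$ for some large $k$. By acyclicity we may compute the maps there.

Filter $\IC_\rho$ by the objects $i_{\mu*}i_\mu^!\IC_\rho$. The map $\hh(h_2^*\ca M(-kx))\to\hh(h_2^*\ca M)$ is cohomologically smooth. So Corollary \ref{cor:svn}(2) and smooth base change show that $i_{\mu*}$ commutes with tensoring by $h_2^*\ca S$. This reduces us to a computation on $\Hck_\mu$.

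There we may work at the level $N=h_1^*\ca M\cap h_2^*\ca M$. We have $g'^*=g'^!\{-r_\mu\}$, so \eqref{eq:lambda} gives
\begin{align*}
\Hom(K\otimes g^*h_1^*\ca S,\ K'\otimes g'^*h_2^*\ca S)
&=\Hom(K\otimes g'_!g^*h_1^*\ca S,\ K'\otimes h_2^*\ca S\{-r_\mu\})\\
&=\Hom(K,\ \lambda_\mu\otimes K'\{-r_\mu/2\}).
\end{align*}
This identifies the graded pieces. Finally, $i_\mu^!\IC_\rho$ lies in degrees at least $-d_\mu$, because $\IC_\rho$ is the relative Verdier dual of a Satake sheaf \cite[\S VI.7]{FS}.
\end{proof}

We now describe the two standard Hecke operators. For $G$, the support of $\IC_{\St}$ is the quadric $Q\to\ca B$ of isotropic lines in $\overline{\ca V}$, and $\IC_{\St}=\Lambda\{m-1\}$.

For $H$, the support is the union of the unit section and the stratum $P^\sharp$ attached to $(1,0,\dots,0)$. Let $P\to\ca B$ be the space of lines in $\overline{\ca W}$. Given such a line, choose a lift $w\in\ca W^+$ of a generator, and put
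\[ \ca W_0=\{u\in\ca W^+:\langle u,w\rangle\in tB^+\}. \]
Choose also $w^*\in\ca W^+$ with $\langle w,w^*\rangle=1$. The points of $P^\sharp$ above the line are the lattices
\begin{equation}\label{eq:lattice}
\ca W_0+B^+(t^{-1}w+aw^*),\qquad a\in B^+/t.
\end{equation}
So $P^\sharp\to P$ is a bundle of affine lines.

\begin{lem}\label{lem:standard}
\begin{enumerate}
\item For $H$, the sheaf $\IC_{\St}$ is $\Lambda\{n\}$ on its support. Its $!$-restriction to the unit section lies in degree $2n$.
\item On $Q$, the local system $\lambda_\mu$ is trivial.
\item On $P^\sharp$, we have $\lambda_\mu=h_1^*\lambda$ for a rank one local system $\lambda$ on $\ca B$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $i$ and $j$ be the inclusions of the unit section and of $P^\sharp$ in the support. The support is resolved by the projective line bundle $\mathbb P(\ca W_0^\perp/\ca W_0)$ over $P$, where $\ca W_0^\perp$ is the dual lattice. The resolution contracts the section $\ca W^+/\ca W_0$, whose normal bundle is fiberwise $\ca O(-2)$. So $i^*j_*\Lambda$ is the cone of a map $\int_P\Lambda\{-1\}\to\int_P\Lambda$ which is fiberwise multiplication by $-2$ times the hyperplane class. As $\ell$ is odd, this cone has rank one cohomology in degrees $0$ and $4n-1$, and no other. Hence $i^!\Lambda$ lies in degree $4n$. It follows that $\Lambda\{n\}$ is both the perverse $!$-extension and the perverse $*$-extension from $P^\sharp$. This proves (1).

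By Theorem \ref{thm:construction}(3) and Proposition \ref{prop:transport}(2), the local system in (2) becomes trivial after pullback along the point $W\otimes\ca O$ of $\Bun_H$. Since $H(F)$ is perfect, it is trivial over the semistable locus of $\Bun_H$. Lemma \ref{lem:purity}(1) then applies to $Q\to\Bun_H$.

For (3), the map $h_1\colon P^\sharp\to\ca B$ is an affine bundle over a projective bundle. So $R^0h_{1*}\mu_4=\mu_4$ and $R^1h_{1*}\mu_4=0$, and every $\mu_4$-torsor on $P^\sharp$ comes from $\ca B$.
\end{proof}

We will see in the next proof that $\lambda=\chi$.

\subsection{Comparison over the cone of decomposable tensors}

Applying $e^*$ to the following theorem gives Theorem \ref{thm:intmain}(2).

\begin{thm}\label{thm:hecke}
In $D(Z)$ there are isomorphisms
\begin{align*}
\chi\otimes T_H\tT&\cong T_G\tT\oplus\bigoplus_{|j|\leq n-m}\tT\{j\} &&\text{if } m\leq n,\\
T_G\tT&\cong(\chi\otimes T_H\tT)\oplus\bigoplus_{|j|<m-n}\tT\{j\} &&\text{if } m>n.
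\end{align*}
\end{thm}

\begin{proof}
Put $d=m+n-1$, $A_G=T_G\tT$ and $A_H=\lambda^{-1}\otimes T_H\tT$. Given a space $Y$ over $\ca B$ with a map $c\colon Y\to\widehat{\Heis}/\ca M^+$, we define $I(Y)\in D(Z)$ by
\[ I(Y)(z)=\int_{y\in Y}\ca S(z\,c(y)). \]

\emph{Step 1: the cone.}
Let $C\subset t^{-1}\ca M^+/\ca M^+$ be the space of tensors $v\otimes t^{-1}w$ with $v\in\overline{\ca V}$ and $w\in\overline{\ca W}$ nowhere zero and $(v,v)=0$. Choose lifts of $v$ and $w$ to $\ca V^+$ and $\ca W^+$, and send the tensor to
\[ (v\otimes t^{-1}w,\,0)\,\ca M^+. \]
This does not depend on the choices. Indeed, after rescaling, another choice satisfies $v'\equiv v$ and $w'\equiv w$ modulo $t$. Then $(v,v')$ and $\langle w,w'\rangle$ are both divisible by $t$, so $\langle v\otimes t^{-1}w,\,v'\otimes t^{-1}w'\rangle$ lies in $B^+$. We put $A_C=I(C)\{d\}$.

\emph{Step 2: the orthogonal side.}
Over the point of $Q$ given by an isotropic line $l$, the module $M'/N$ in \eqref{eq:Phi} is $l\otimes t^{-1}\overline{\ca W}$. Let $Y_G\to Q$ be this vector bundle, which has rank $2n$. By \eqref{eq:Phi}, \eqref{eq:lambda} and Lemma \ref{lem:standard}(2), we have $A_G=I(Y_G)\{d\}$. The complement of the zero section in $Y_G$ is $C$. So there is a triangle
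\begin{equation}\label{eq:triG}
A_C\to A_G\to E_G\otimes\tT,\qquad E_G=\textstyle\int_Q\Lambda\{d\}.
\end{equation}

Let $h$ denote the hyperplane class. Since $\ell$ is odd, the cohomology of $Q$ is the sum of the span of $1,h,\dots,h^{2m-2}$ and a primitive line in the middle degree. The monodromy of this line is given by the discriminant of $\overline{\ca V}$, which is that of $V$. So the cohomology sheaves of $E_G$ consist of
\begin{equation}\label{eq:EG}
\Lambda\{d-i\}\quad(0\leq i\leq2m-2)\qquad\text{and}\qquad\chi\{n\}.
\end{equation}

\emph{Step 3: the symplectic side.}
Let $Y_H\to P^\sharp$ be the total space of $M'/N$, which has rank $2m$. By Lemma \ref{lem:standard}(1) and (3), there is a triangle
\[ I(Y_H)\{d+1\}\to A_H\to\lambda^{-1}\{n\}\otimes\tT. \]
Let $Y'\to P$ be the bundle with fiber $\overline{\ca V}\otimes t^{-1}w$. Then $Y_H\to Y'$ is a bundle of affine lines, with the coordinate $a$ of \eqref{eq:lattice}. In $\widehat{\Heis}/\ca M^+$ we have
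\[ \bigl(v\otimes(t^{-1}w+aw^*),\,0\bigr)=\bigl(v\otimes t^{-1}w,\ -\tfrac12a(v,v)t^{-1}\bigr). \]
Where $(v,v)\neq0$, the integral over $a$ vanishes by \eqref{eq:central} and Lemma \ref{lem:orth}(3). Where $(v,v)=0$, the integrand does not depend on $a$, and the integral contributes $\{-1\}$. The locus $(v,v)=0$ in $Y'$ is the union of the open part $C$ and the zero section $P$.

So there is a map $A_C\to A_H$ whose cone is an extension of objects in the image of \eqref{eq:ff}. By full faithfulness, we get triangles
\begin{equation}\label{eq:triH}
A_C\to A_H\to E_H\otimes\tT,\qquad \textstyle\int_P\Lambda\{d\}\to E_H\to\lambda^{-1}\{n\}.
\end{equation}
The cohomology sheaves of $E_H$ thus have the graded pieces
\begin{equation}\label{eq:EH}
\Lambda\{d-i\}\quad(0\leq i\leq2n-1)\qquad\text{and}\qquad\lambda^{-1}\{n\}.
\end{equation}

\emph{Step 4: extending maps.}
Proposition \ref{prop:bound} and Lemma \ref{lem:standard} give
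\begin{equation}\label{eq:costalk}
\ca R(A_G)=\textstyle\int_Q\Lambda\{m-n-1\},\qquad \ca R(A_H)\in D^{\geq\min(2m-2n,\,2n)}.
\end{equation}
We use these bounds through the following observation. Suppose that $A_C\to A_1$ has cone $E_1\otimes\tT$, and that for some integer $k$ we have $E_1\in D^{\leq k-2}$ and $\ca R(A_2)\in D^{\geq k}$. Then
\begin{equation}\label{eq:extend}
\Hom(A_1,A_2)\xrightarrow{\ \sim\ }\Hom(A_C,A_2),
\end{equation}
because neither $E_1$ nor $E_1[-1]$ has a non-zero map to $\ca R(A_2)$.

\emph{Step 5: the case $m\leq n$.}
Put $k=n-m$. We have
\[ E_G\in D^{\leq-2k-2},\quad \ca R(A_H)\in D^{\geq-2k},\quad E_H\in D^{\leq2k},\quad\ca R(A_G)\in D^{\geq2k+2}. \]
By \eqref{eq:extend}, there are unique maps $A_G\to A_H\to A_G$ compatible with the maps from $A_C$, and their composite is the identity. So $A_G$ is a direct summand of $A_H$. Passing to cones gives a split injection $E_G\to E_H$, and the complement of $A_G$ is $\operatorname{cone}(E_G\to E_H)\otimes\tT$.

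By \eqref{eq:EG} and \eqref{eq:EH}, the cohomology sheaves of $E_G$ and $E_H$ have the same ranks in degrees at most $-2k-2$. Hence $E_G\cong\tau_{\leq-2k-2}E_H$. Taking determinants in degree $-2n$ gives $\lambda^{-1}\cong\chi$. By the projective bundle formula, the cone is
\[ \tau_{\geq-2k}E_H=\tau_{\geq-2k}\textstyle\int_P\Lambda\{d\}=\displaystyle\bigoplus_{|j|\leq k}\Lambda\{j\}. \]
This proves the first isomorphism.

\emph{Step 6: the case $m>n$.}
Put $k=m-n-1$ and $E_0=\bigoplus_{|j|\leq k}\Lambda\{j\}$. The classes $1,h,\dots,h^{2k}$ define a map $E_0\to\int_Q\Lambda\{k\}$. Its Poincar\'e dual is a map $E_G\to E_0$. Consider the composite
\[ E_0\otimes\tT\to\textstyle\int_Q\Lambda\{k\}\otimes\tT\to A_G\to E_G\otimes\tT\to E_0\otimes\tT, \]
in which the second arrow is the Gysin map of the zero section of $Y_G$. The middle two arrows compose to multiplication by the Euler class of $Y_G$, which is fiberwise $h^{2n}$. So the composite is multiplication by $\deg Q=2$ on each cohomology sheaf of $E_0$, and it is an isomorphism.

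We obtain $A_G\cong(E_0\otimes\tT)\oplus A_G'$. The cone of $A_C\to A_G'$ is $E_G'\otimes\tT$, where $E_G'=\operatorname{cone}(E_0\to E_G)$. The cohomology sheaves of $E'_G$ consist of $\Lambda\{d-i\}$ for $0\leq i\leq2n-1$ and $\chi\{n\}$. So $E_G'$ and $E_H$ lie in $D^{\leq-2}$.

We also have $\ca R(A_G)=E_0\oplus\ca R(A_G')$. Comparing ranks in \eqref{eq:costalk} shows that $\ca R(A_G')$ lies in $D^{\geq2}$, as does $\ca R(A_H)$. By \eqref{eq:extend}, there are mutually inverse maps between $A_G'$ and $A_H$ compatible with the maps from $A_C$. Thus $E_G'\cong E_H$, and determinants in degree $-2n$ again give $\lambda^{-1}\cong\chi$. This proves the second isomorphism.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{The theta lifting functor}\label{ssec:functor}

We define
\[ \theta\colon D(\Bun_G)\to D(\Bun_H),\qquad\theta(A)=\int_{\Bun_G}\Theta\otimes A, \]
and use the same formula over $\Div^1$. Suppose that $A$ is the extension by zero of a smooth representation $\pi$ of $G(F)$. After a choice of Haar measure, the stalk of $\theta(A)$ at the trivial bundle is then the complex of derived $G(F)$-coinvariants of $\omega_{V,W}\otimes\pi$.

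\begin{cor}\label{cor:functor}
Functorially in $A\in D(\Bun_G)$, there are isomorphisms in $D(\Bun_H\times\Div^1)$
\begin{align*}
\chi\otimes T_H\theta(A)&\cong\theta(T_GA)\oplus\bigoplus_{|j|\leq n-m}\theta(A)\{j\}&&\text{if } m\leq n,\\
\theta(T_GA)&\cong(\chi\otimes T_H\theta(A))\oplus\bigoplus_{|j|<m-n}\theta(A)\{j\}&&\text{if } m>n.
\end{align*}
\end{cor}

\begin{proof}
By base change and the projection formula, $T_H\theta(A)=\int_{\Bun_G}T_H\Theta\otimes A$. The correspondence $Q$ is symmetric under exchange of $h_1$ and $h_2$. So both $\theta(T_GA)$ and $\int_{\Bun_G}T_G\Theta\otimes A$ are the $!$-pushforward of $h_1^*A\otimes h_2^*\Theta\{m-1\}$ from $Q$ to $\Bun_H\times\Div^1$. Now apply Theorem \ref{thm:intmain}.
\end{proof}

\subsection{Fargues--Scholze parameters}\label{ssec:param}

We recall what we need from \cite[\S\S IX.2--IX.7]{FS}. Let $J$ be a connected reductive group, $\rho$ a representation of ${}^LJ$ over $R$, and $\tau\in W_F$. The Hecke operator $T_{\rho\boxtimes\rho^\vee}$ with two legs takes values in $W_F^2$-equivariant objects of $D(\Bun_J)$. These form a full subcategory of $D(\Bun_J\times(\Div^1)^2)$. The excursion operator attached to $(\rho,\tau)$ is the composite
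\[ \mathrm{id}\xrightarrow{\ \mathrm{coev}\ }T_{\rho\boxtimes\rho^\vee}\xrightarrow{\ (\tau,1)\ }T_{\rho\boxtimes\rho^\vee}\xrightarrow{\ \mathrm{ev}\ }\mathrm{id}, \]
where the outer maps are defined on the diagonal.

On smooth representations of $J(F)$, this operator is given by an element of the Bernstein center over $R$, whose value on an irreducible $\pi$ is $\operatorname{tr}\rho(\varphi_\pi(\tau))$. The construction is compatible with change of coefficients, products and isomorphisms of groups, character twists, contragredients and parabolic induction. For tori it is class field theory. We write $z_{G,\tau}$ and $z_{H,\tau}$ for the elements attached to $\St$.

\begin{prop}\label{prop:exc}
Suppose that $m=n\geq3$. There are $a,b\in R$ such that, for all $\tau\in W_F$,
\[ \chi(\tau)z_{H,\tau}=az_{G,\tau}+b\qquad\text{on }\omega_{V,W}. \]
\end{prop}

\begin{proof}
For a non-zero dominant coweight $\mu$ of $G$ we have
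\[ r_\mu-d_\mu\geq\bigl(2n-(2m-2)\bigr)\sum_i|\mu_i|\geq2. \]
By Proposition \ref{prop:bound}, for every representation $\rho'$ of ${}^LG$, only the unit section contributes to $\Hom(\tT,T_{\rho'}\tT)$. So the natural map
\begin{equation}\label{eq:rigid}
H^0(\Bun,\Lambda)\otimes\Hom_{{}^LG}(1,\rho')\to\Hom(\tT,T_{\rho'}\tT)
\end{equation}
is bijective. By adjunction, the analogous statement holds for maps $T_{\rho'}\tT\to\tT$.

Let $\rho=\chi\otimes(\St\oplus1)$, a self-dual representation of ${}^LG$. Theorem \ref{thm:hecke} gives an isomorphism $\wt\alpha\colon T_H\tT\to T_\rho\tT$. Put $\alpha=e^*\wt\alpha$. Indicating the legs by superscripts, we obtain an isomorphism on $\Bun\times(\Div^1)^2$:
\[ \beta\colon T_H^1T_H^2\Theta\xrightarrow{\ \alpha\ }T_H^1T_\rho^2\Theta=T_\rho^2T_H^1\Theta\xrightarrow{\ \alpha\ }T_\rho^2T_\rho^1\Theta=T_{\rho\boxtimes\rho}\Theta. \]
In particular $\beta$ is $W_F^2$-equivariant. Its restriction to the diagonal is $e^*\wt\beta$, where $\wt\beta\colon T_HT_H\tT\to T_{\rho\otimes\rho}\tT$ is formed from $\wt\alpha$ in the same way.

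The coevaluation and evaluation maps for $H$ come from maps of Satake sheaves, so they also lift to $Z$. By \eqref{eq:rigid}, on each component of $\Bun$ the maps $\wt\beta\circ\mathrm{coev}$ and $\mathrm{ev}\circ\wt\beta^{-1}$ are induced by an invariant vector and an invariant linear form on $\rho\otimes\rho$. The invariants of $\rho\otimes\rho$ are free of rank two, spanned by the coevaluations of $\chi\otimes\St$ and of $\chi$. The invariant forms are likewise spanned by the two evaluations.

Transporting the excursion operator for $H$ through $\beta$, we find that on each component it equals $\chi(\tau)(az_{G,\tau}+b)$, with $a,b\in\Lambda$ independent of $\tau$. Restricting to the trivial stratum gives the required identity on $\omega_{V,W}/\ell^s$.

For each $s$, the pairs $(a,b)$ satisfying this identity form a non-empty coset of a submodule of $(R/\ell^s)^2$. These modules have finite length, so the inverse system is Mittag-Leffler and has a non-empty limit. An element of the limit works, because $\omega_{V,W}$ is $\ell$-adically separated.
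\end{proof}

To find the constants and to change the ranks, we use the work of Kudla. We pass to complex coefficients and to the full orthogonal group. For an irreducible representation $\pi$ of $\mathrm O(V)(F)$, all constituents of $\pi|_{G(F)}$ give the same $\St\circ\varphi$, which we denote by $\St\circ\varphi_\pi$.

Suppose that $\pi$ has cuspidal support $(\pi_1,\dots,\pi_k;\pi_0)$, where $\pi_0$ is the factor on a smaller orthogonal group. We put
\[ \mathrm{gl}(\pi)=\sum_{i\geq1}(\varphi_{\pi_i}+\varphi_{\pi_i}^\vee), \]
so that $\St\circ\varphi_\pi=\mathrm{gl}(\pi)+\St\circ\varphi_{\pi_0}$. We use the same notation for $H$. For $k\geq0$, put $[k]=\sum_{|j|\leq k}|\cdot|^j$ and $[-k-1]=-[k]$. We say that a pair $(\pi,\sigma)$ of irreducible representations \emph{occurs} if $\pi\otimes\sigma$ is a quotient of the Weil representation. The following statements are contained in \cite[\S2]{Kud} and \cite[Chapter 3]{MVW}.

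\begin{enumerate}
\item[(K1)] If $(\pi,\sigma)$ occurs, then $\pi$ is a member of an occurring pair for every larger symplectic space, and $\sigma$ is a member of one for every larger space in the Witt tower of $V$.
\item[(K2)] If $(\pi,\sigma)$ occurs, then so does $(\pi_0,\sigma_0)$. Given the Witt tower of $V$, each of $\pi_0$ and $\sigma_0$ determines the other. If they live on spaces of dimensions $2m_0$ and $2n_0$, then
\[ \chi\otimes\mathrm{gl}(\sigma)-\mathrm{gl}(\pi)=[n-m]-[n_0-m_0]. \]
\item[(K3)] Suppose that $V$ and $W$ are obtained from $V_1$ and $W_1$ by adding a hyperbolic plane, and that $(\pi',\sigma')$ occurs for $(V_1,W_1)$. For every character $\eta$ of $F^\times$, the normalized Jacquet module of $\omega_{V,W}$ along the stabilizer of a line in $W$ has the subquotient
\[ \operatorname{Ind}(\eta\otimes\pi')\otimes(\chi\eta^{-1}\otimes\sigma'), \]
where $\operatorname{Ind}$ denotes normalized parabolic induction.
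\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:intparam}]
Suppose first that $m=n\geq3$. Then $V$ is isotropic, and (K3) applies. For every unramified $\eta$, it shows that $\omega_{V,W}$ has an irreducible subquotient on which $z_{G,\tau}$ and $\chi(\tau)z_{H,\tau}$ each act as $\eta(\tau)+\eta(\tau)^{-1}$ plus a constant independent of $\eta$. Taking $\tau$ to be a Frobenius element gives $a=1$ in Proposition \ref{prop:exc}. Taking $\tau=1$ gives $2n+1=2n+b$. So $\chi(\tau)z_{H,\tau}=z_{G,\tau}+1$ on $\omega_{V,W}$.

For general $m$ and $n$ and an occurring pair $(\pi,\sigma)$, consider the virtual representation
\[ \delta(\pi,\sigma)=\chi\otimes(\St\circ\varphi_\sigma)-\St\circ\varphi_\pi-[n-m]. \]
We have just shown that it vanishes if $m=n\geq3$. By (K2), we have $\delta(\pi,\sigma)=\delta(\pi_0,\sigma_0)$. So $\delta$ does not change when we keep one member of the pair and move the other within its Witt tower. By (K1), we can enlarge first $W$ and then $V$ until $m=n\geq3$. Hence $\delta(\pi,\sigma)=0$ for every occurring pair.

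It remains to treat subquotients and general coefficient fields. The coefficients of the characteristic polynomial of $\St\circ\varphi(\tau)$ are given, up to sign, by the excursion operators attached to the exterior powers of $\St$. So the equality of characteristic polynomials of $\tau$ asserted in the theorem amounts to the vanishing of finitely many elements $z$ of the Bernstein center of $G(F)\times H(F)$ over $R$. We have shown that each such $z$ kills every occurring $\pi\otimes\sigma$.

The complex Weil representation is pre-unitary and has countable dimension. The direct integral decomposition of its completion is therefore defined pointwise on it \cite[\S1]{Ber}, so it embeds in the product of its irreducible quotients. Thus $z$ kills $\omega_{V,W}\otimes_R\mathbb C$, and hence $\omega_{V,W}$ itself. It then kills every subquotient of $\omega_{V,W}\otimes_RE$. The Brauer--Nesbitt theorem completes the proof.
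\end{proof}

\end{document}
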